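\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,esint,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Failure of $C^1$ regularity for orthotropic functionals]{Failure of $C^1$ regularity for orthotropic functionals with subquadratic growth}
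\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that orthotropic $p$-harmonic functions need not be differentiable. For every $p>1$ close enough to $1$, the orthotropic $p$-Laplace equation in sufficiently high dimension has an entire Lipschitz solution which is not differentiable at the origin. For every $1<p<2$, differentiability also fails for an orthotropic functional whose N-function is smooth on $(0,\infty)$, equals $t^p/p$ near zero, and satisfies the usual $(p,q)$-growth assumption. The solutions are trapped between two homogeneous barriers which leave no room for a linear function. The barriers are built from the lines of a finite affine plane.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the differentiability of local minimizers of the orthotropic functional
\begin{equation}\label{functional}
\mathfrak F_\phi(U;\Omega):=\sum_{i=1}^n\int_\Omega\phi(|U_{y_i}|)\,dy .
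\end{equation}
Here $\Omega\subset\R^n$ is open, and $\phi\in C^1([0,\infty))\cap C^2((0,\infty))$ is an N-function such that, for some $1<p\le q<\infty$,
\begin{equation}\label{growth}
p-1\le\frac{t\phi''(t)}{\phi'(t)}\le q-1\qquad\text{for all }t>0 .
\end{equation}

\begin{definition}
We call $U\in W^{1,\phi}_{\loc}(\Omega)$ a local minimizer of $\mathfrak F_\phi$ if $\mathfrak F_\phi(U;B)\le\mathfrak F_\phi(U+\zeta;B)$ whenever $B\Subset\Omega$ is a ball and $\zeta\in C^1_0(B)$.
\end{definition}

By convexity, local minimizers are exactly the weak solutions of the Euler--Lagrange equation. For $\phi(t)=t^p/p$ this is the orthotropic $p$-Laplace equation
\begin{equation}\label{mainPDE}
\sum_{i=1}^n\big(|U_{y_i}|^{p-2}U_{y_i}\big)_{y_i}=0 .
\end{equation}

For the isotropic integrand $\phi(|\xi|)$, condition \eqref{growth} makes all eigenvalues of the Hessian comparable, and local minimizers are $C^{1,\alpha}$ in every dimension. This is due to Lieberman \cite{Lie91}; see Diening, Stroffolini and Verde \cite{DSV09} for systems. The Hessian of the orthotropic integrand has eigenvalues $\phi''(|\xi_i|)$. These can vanish or blow up along whole hyperplanes, and much less is known.

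Boundedness of the gradient is well understood. After early work of Ural'tseva and Urdaletova \cite{UU} and the results of Bousquet, Brasco and Julin \cite{BBJ16}, it was proved by Bousquet, Brasco, Leone and Verde \cite{BBLV18} that solutions of \eqref{mainPDE} are locally Lipschitz for $p\ge2$. For $1<p<2$ this follows from a theorem of Fonseca and Fusco \cite{FF97}. Exponents depending on the direction are treated in \cite{BB20,BBL24}. Recently Lee, Ok and Stroffolini \cite{LOS26} proved the Lipschitz estimate for \eqref{functional} under \eqref{growth} with $p\ge2$.

The next question is whether the gradient is continuous. In the plane, Bousquet and Brasco \cite{BB18} proved that solutions of \eqref{mainPDE} are $C^1$ for every $p>1$; see also \cite{DS10,LR18,Ric19}. Still in the plane, Miao and Xiao \cite{MX26} obtained $C^{1,\alpha}$ estimates, and Katgi \cite{Kat26} obtained the optimal exponent for $p>2$. For $n\ge3$ the $C^1$ question is recorded as open in the introduction of \cite{BBL24}, already for \eqref{mainPDE}. We show that in general the answer is negative.

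\begin{theorem}\label{thm:main}
There is $p_0\in(1,2)$ with the following property. For every $p\in(1,p_0)$ there are $n\in\mathbb N$ and a Lipschitz function $U:\R^n\to\R$ which is a weak solution of \eqref{mainPDE} in $\R^n$ and is not differentiable at the origin.
\end{theorem}

Thus, for these $p$ and $n$, the Lipschitz regularity of \cite{FF97} cannot be improved to $C^1$, and entire solutions with bounded gradient need not be affine. In the class \eqref{growth}, singularities occur for every lower exponent below $2$.

\begin{theorem}\label{thm:orlicz}
For every $p\in(1,2)$ there are $q<\infty$, $n\in\mathbb N$ and an N-function $\phi\in C^\infty((0,\infty))$ satisfying \eqref{growth}, with
\[
\phi(t)=\frac{t^p}{p}\ \text{ for }0\le t\le1,\qquad \frac{t^p}p\le\phi(t)\le\frac{2t^p}p\ \text{ for all }t\ge0,
\]
such that $\mathfrak F_\phi$ has a bounded continuous local minimizer in a ball of $\R^n$ which is not differentiable at the center.
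\end{theorem}

Adding variables gives examples in all larger dimensions. Our dimensions are very large, and we do not estimate them. The construction does not decide what happens in low dimensions, or for \eqref{mainPDE} with $p\ge p_0$.

The closest earlier result that we know is due to Mooney \cite{Moo20}, who found a strictly convex integrand on $\R^4$ with a Lipschitz minimizer that is not $C^1$. There the minimizer is chosen first and the integrand is built to fit it. That freedom is not available for \eqref{mainPDE}, and we do not produce an explicit solution.

Our argument starts from a linear change of variables, which reduces both theorems to integrands of the form $F(\xi)=\sum_i\phi(|b_i\cdot\xi+s_i|)$ on $\R^N$. The number of terms is unrestricted, and it becomes the dimension $n$. We arrange that $F$ is close to $F_0+W$, where $F_0$ is $C^2$ and uniformly convex, and $W$ is a very small sum of $p$-th powers. We then construct barriers $\underline u\le\overline u$, homogeneous of degree one. They touch along $N$ subspaces $Z_a$, on which their common gradient is the $a$-th coordinate vector. A function between them cannot be differentiable at the origin.

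Near $Z_a$ the barriers differ from the coordinate $x_a$ by a profile $d^\gamma\rho^{1-\gamma}$, where $d$ measures the distance from $Z_a$ and $\rho$ the position along $Z_a$. This is the shape of the counterexamples of Giaquinta \cite{Gia87} and Marcellini \cite{Mar87} to boundedness under anisotropic growth. The term $W$ makes it a supersolution close to $Z_a$, and this is where $p<2$ is used. Elsewhere $W$ is an error, so it must be weak. The two demands are compatible because $Z_a$ has large dimension: $F_0$ alone supports the profile until it has become extremely small.

Away from the subspaces $Z_a$, we index the coordinates by the points of a finite affine plane, and we obtain $\overline u$ by rounding the convex edges of $\min_L\max_{a\in L}x_a$. Here $L$ runs through half of the lines, and the other half is used for $\underline u$. The barriers are ordered because lines from different halves always meet. This is the elementary half of the bottleneck duality of Edmonds and Fulkerson \cite{EF70}.

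Section~\ref{sect:prelim} contains the change of variables and a comparison lemma. In Section~\ref{sect:model} we define $F_0$ and $W$. The barriers are constructed in Section~\ref{sect:barriers}, and the theorems are proved in Section~\ref{sect:proof}.

\section{Preliminaries and notation}\label{sect:prelim}

We write $\partial_b=b\cdot\nabla$ for any vector $b$, not necessarily of unit length, and $B_r=B_r(0)$. Matrices carry the operator norm.

\subsection{Solutions and known results}
Let $1<p<2$. We call $F\in C^1(\R^N)$ a \emph{standard integrand} if it is strictly convex and $A^{-1}|\xi|^p-A\le F(\xi)\le A(1+|\xi|^p)$ for some $A>0$. A function $u$ is an \emph{$F$-solution} if $\operatorname{div}\nabla F(\nabla u)=0$ weakly, and an \emph{$F$-supersolution} if $\operatorname{div}\nabla F(\nabla u)\le0$ weakly. For standard integrands, strict convexity gives the weak comparison principle. We use two further facts.

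\begin{itemize}
\item[(a)] If $F$ is standard, the minimizer of $\int F(\nabla u)\,dx$ in a bounded Lipschitz domain with Lipschitz boundary values is continuous up to the boundary; see \cite[Chapter 7]{Giu03}.
\item[(b)] Weak solutions of \eqref{mainPDE} in a neighborhood of $\overline{B_{2r}}$ satisfy
\[
\|\nabla U\|_{L^\infty(B_r)}^p\le C(n,p)\fint_{B_{2r}}|\nabla U|^p\,dy;
\]
see \cite[Theorem 2.2]{FF97} and the introduction of \cite{BBJ16}.
\end{itemize}

\subsection{A change of variables}

\begin{lemma}\label{lem:lift}
Let $\phi$ satisfy \eqref{growth} and be comparable to $t^p$. Let $b_1,\dots,b_n$ span $\R^N$, let $s\in\R^n$, and put
\begin{equation}\label{ridge}
F(\xi)=\sum_{i=1}^n\phi(|b_i\cdot\xi+s_i|),\qquad \pi y=\sum_{i=1}^ny_ib_i .
\end{equation}
If $u\in W^{1,p}(B_1)$ is an $F$-solution in $B_1\subset\R^N$, then $U(y)=u(\pi y)+s\cdot y$ is a local minimizer of $\mathfrak F_\phi$ in $\pi^{-1}(B_1)\subset\R^n$.
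\end{lemma}

\begin{proof}
Let $f(t)=\phi(|t|)$. We have $U_{y_i}=(b_i\cdot\nabla u)\circ\pi+s_i$. Given $\zeta\in C_0^\infty(\pi^{-1}(B_1))$, let $\tilde\zeta\in C_0^\infty(B_1)$ be the density of the push-forward of $\zeta\,dy$ under $\pi$. The push-forward of $\zeta_{y_i}\,dy$ has density $\partial_{b_i}\tilde\zeta$. Hence
\[
\sum_i\int f'(U_{y_i})\zeta_{y_i}\,dy=\sum_i\int f'(b_i\cdot\nabla u+s_i)\,\partial_{b_i}\tilde\zeta\,dx=\int\nabla F(\nabla u)\cdot\nabla\tilde\zeta\,dx=0.\qedhere
\]
\end{proof}

\subsection{Comparison for nearby integrands}
The following consequence of Stampacchia's truncation method lets us perturb an integrand in $C^1$, with no control of second derivatives. It matters that the constant is polynomial in $N$.

\begin{lemma}\label{lem:comp}
Let $F$ be a standard integrand. Let $G\in C^1(B_4)$ and $\kappa,\epsilon>0$ be such that $G-\frac\kappa2|\cdot|^2$ is convex and $|\nabla F-\nabla G|\le\epsilon\le\kappa/2$ in $B_4$. Let $D$ be an open subset of a ball of radius $\varrho$. Suppose that $u\in W^{1,p}(D)\cap C(\overline D)$ is an $F$-solution, that $v\in C^1(\overline D)$ is a $G$-supersolution with $|\nabla v|\le2$, and that $u\le v$ on $\partial D$. Then
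\[
u\le v+16N\epsilon\varrho/\kappa\qquad\text{in }D.
\]
\end{lemma}

\begin{proof}
Put $w=u-v$, $\ell=2\epsilon/\kappa\le1$ and $E=(\nabla F(\nabla u)-\nabla G(\nabla v))\cdot\nabla w$. Monotonicity of $\nabla F$ gives $E\ge-\epsilon|\nabla w|$. Where $|\nabla w|\ge\ell$, it also gives, with $e=\nabla w/|\nabla w|$,
\[
\nabla F(\nabla u)\cdot e\ge\nabla F(\nabla v+\ell e)\cdot e\ge\nabla G(\nabla v)\cdot e+\kappa\ell-\epsilon,
\]
so that $E\ge\epsilon|\nabla w|$ there. In all cases $E\ge\epsilon(|\nabla w|-2\ell)$.

For $h>0$ let $A_h=\{w>h\}$ and $I(h)=\int_D(w-h)_+\,dx$. Testing with $(w-h)_+$ yields $\int_{A_h}E\,dx\le0$, hence $\int_{A_h}|\nabla w|\,dx\le2\ell|A_h|$. By H\"older's inequality and the Sobolev inequality $\|f\|_{N/(N-1)}\le\|\nabla f\|_1$,
\[
I(h)\le2\ell|A_h|^{1+1/N}=2\ell\,(-I'(h))^{1+1/N}\qquad\text{for a.e. }h>0.
\]
Integrating, we find $\sup w\le2\ell(N+1)|D|^{1/N}$. Finally, $|D|^{1/N}\le2\varrho$.
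\end{proof}

\section{The model integrand}\label{sect:model}

\subsection{Parameters}
Fix a smooth positive function $\cG$ on $\R^2\setminus\{0\}$, positively homogeneous of degree one, such that
\[
\cG(y,\nu)=y+4\nu\qquad\text{if }\nu\ge0\text{ and }y\ge-3\nu .
\]
Choose $C_0\ge1$ with $C_0^{-1}\le\cG(y,\nu)/(|y|+|\nu|)\le C_0$, and set
\[
\kappa_0=10^{-5}C_0^{-3},\qquad\kappa_1=10^{-5}\kappa_0,\qquad\theta=10^{-4}\kappa_1 .
\]
These are absolute constants. Let $k$ be a large integer such that $2k-1$ is prime, and put
\begin{equation}\label{parameters}
\eta=k^{-10},\qquad R=k^{300},\qquad\delta=R^{-1000/\theta},\qquad\lambda=\delta^{10}.
\end{equation}
Then $\delta^{31}=k^{-M_0}$ for an absolute constant $M_0$. We fix $p_1\in(1,2)$ and an even integer $\gamma$ with
\begin{equation}\label{gamma}
\gamma(2-p_1)\ge4M_0+10,
\end{equation}
and we consider exponents in the range
\begin{equation}\label{range}
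1+\delta^{21}\le p\le p_1 .
\end{equation}
From now on, \emph{every statement is made for $k$ larger than a threshold depending only on $\gamma$}. The letter $C$ and the symbol $O(\cdot)$ stand for absolute constants, while $C_\gamma$ may depend on $\gamma$. None of them depends on $k$ or $p$.

\subsection{The affine plane}
Let $P$ be the affine plane over the field with $2k-1$ elements. It has $N=(2k-1)^2$ points, and we identify $\R^N$ with $\R^P$. The letters $a,c$ denote points of $P$, and $e_a$ is a coordinate vector. For $S\subset P$, let $\one_S$ be its indicator vector and $(x)_S$ the average of $x\in\R^N$ over $S$. We write $\one=\one_P$ and
\[
[x]:=\operatorname{dist}(x,\R\one).
\]

The lines of $P$ form $2k$ parallel classes, which we label $\cL_1,\dots,\cL_k,\cL_1^*,\dots,\cL_k^*$. Put $\cL=\bigcup_j\cL_j$ and $\cL^*=\bigcup_j\cL^*_j$. Distinct lines share at most one point, and each line of $\cL$ meets each line of $\cL^*$. Let $L_{a,j}\in\cL_j$ and $L^*_{a,j}\in\cL^*_j$ be the lines through $a$. The sets
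\[
E_{a,j}:=(L_{a,j}\cup L^*_{a,j})\setminus\{a\},\qquad j=1,\dots,k,
\]
partition $P\setminus\{a\}$. For $a\in L\in\cL_j$ put $T_{a,L}=L_{a,j+1}\setminus\{a\}$, with indices modulo $k$. For $a\in L\in\cL^*_j$ put $T_{a,L}=L^*_{a,j+1}\setminus\{a\}$. For a fixed line $L$, the sets $T_{a,L}$, $a\in L$, partition $P\setminus L$. We also fix a point $a_L$ on every line $L$.

\subsection{The integrand}
Let $\omega(s)=\min\{1,(2-s)_+\}$. We define families of vectors $b\in\R^N$, each with a coefficient function $\chi_b:\R\to[0,1]$.

\begin{itemize}
\item For each point $a$, the family $\cV_a$ consists of the $k$ vectors
\[
b_j=k\one_{E_{a,j}}+\delta^{2/5}\one_{P\setminus\{a\}},\qquad\text{with }\ \chi_b(s)=\max\{1,s\}^{-100}\,\omega(s/R).
\]
\item For each line $L\in\cL\cup\cL^*$ and each $a\in L$, the pair $\cB_{a,L}$ consists of
\[
b^i=\one_{P\setminus L}+ik\one_{T_{a,L}}+\delta^{4/5}\one_{L\setminus\{a\}}\quad(i=0,1),\qquad\text{with }\ \chi_b(s)=R^{-50}\omega(s/R^6).
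\]
\item For each line $L\in\cL\cup\cL^*$, the pair $\cC_L$ consists of
\[
b^i=\one_{P\setminus L}+ik\one_{T_{a_L,L}}\quad(i=0,1),\qquad\text{with }\ \chi_b(s)=R^{-50}\omega(s/R^8)\big(1-\omega(s/R^5)\big).
\]
\item The coordinate vectors are taken with $\chi_b\equiv\delta^4$.
\end{itemize}

Let $\cD$ be the list of all these vectors. Choose $f_b$ with $f_b''(s)=\chi_b(s/\delta)$, and define
\[
F_0(\xi):=\sum_{b\in\cD}f_b(b\cdot\xi).
\]
Then $F_0\in C^2(\R^N)$, $D^2F_0\ge\delta^4I$, and
\[
\operatorname{div}\nabla F_0(\nabla v)=\sum_{b\in\cD}\chi_b(\delta^{-1}\partial_bv)\,\partial_b^2v .
\]
The singular part of the integrand is $W=\sum_{a\in P}W_a$, where
\[
W_a(\xi):=\frac\lambda p\sum_{j=1}^k|w_{a,j}\cdot\xi|^p,\qquad w_{a,j}:=k\one_{E_{a,j}}-\one_{P\setminus\{a\}} .
\]
Note that $w_{a,j}\cdot e_a=0$, while $|w_{a,j}\cdot e_c|\ge1$ for $c\ne a$. There are at most $k^4$ vectors $b$ and $w_{a,j}$ altogether, and each has length at most $k^2$. The definitions treat $\cL$ and $\cL^*$ in the same way.

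\begin{definition}
An integrand $F$ is \emph{admissible} on an open set if $F-W$ is $C^2$ there and $|D^2(F-W-F_0)|\le\lambda$ there.
\end{definition}

\section{Barrier inequalities}\label{sect:barriers}

The upper barrier will be the minimum of functions $v_L$, $L\in\cL$, and $v_a$, $a\in P$. Each of them satisfies
\begin{equation}\label{invariance}
v(sx+h\one)=s\,v(x)+h\qquad(s>0,\ h\in\R),
\end{equation}
so it is enough to work at points with $[x]=1$.

\subsection{Auxiliary functions}
We use two kinds of \emph{frames}, that is, lists $(S_0;S_1,\dots,S_m)$ of disjoint subsets of $P$.
\begin{itemize}
\item The frame of a point $a$ has $S_0=\{a\}$ and $S_j=L_{a,j}\setminus\{a\}$. Here $m=k$.
\item The frame of a line $L\in\cL$ has $S_0=L$, and the $S_i$ are the sets $T_{c,L}$, $c\in L$. Here $m=2k-1$.
\end{itemize}
A bar denotes the average over $i=1,\dots,m$. Given a frame, define
\[
Y_i=(x)_{S_i}-(x)_{S_0},\qquad\mu^2=\sum_{i=1}^m\sum_{c\in S_i}\big(x_c-(x)_{S_i}\big)^2,\qquad\nu^2=\mu^2+\eta^2[x]^2,
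\]
with $\mu,\nu\ge0$, and then
\[
g=\cG(\bar Y,\nu),\qquad r_i=(Y_i^2+g^2)^{1/2},\qquad z=g\,\Xi(\kappa_0\bar r/g).
\]
Here $\Xi:[0,\infty)\to[\frac14,1]$ is a fixed smooth function with $\Xi(s)=1-s$ for $s\le\frac12$ and $\Xi(s)=\frac14$ for $s\ge1$. We write $g_a,z_a$ or $g_L,z_L$ to indicate the frame. These functions are smooth and positive off $\R\one$, positively homogeneous of degree one, and invariant under $x\mapsto x+h\one$. We extend them by zero to $\R\one$. At points with $[x]=1$ we have $|Y_i|\le2$ and $\eta\le\nu\le2$, and therefore
\begin{equation}\label{crude}
\eta/C\le g/4\le z\le g\le C,\qquad|\nabla g|+|\nabla\bar r|+|\nabla z|\le C,\qquad|D^2z|\le C/\eta .
\end{equation}

Let $x\notin\R\one$. We call $x$ \emph{regular} for the frame if $\kappa_0\bar r<g/2$. Near such a point, $z=g-\kappa_0\bar r$. We call $x$ \emph{positive} for the frame if each $S_i$, $i\ge1$, contains a point $c$ with $x_c\ge(x)_{S_0}-\eta[x]$. In that case $Y_i\ge-2\nu$ for all $i$. Hence $g=\bar Y+4\nu$ near $x$, and $\overline{|Y|}\le g$ and $\bar r\le2g$ at $x$. In particular, positive points are regular.

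We shall need the quantity
\[
Q_b[z]:=\partial_b^2z+10\theta\,(\partial_bz)^2/z .
\]
By \eqref{crude}, we have $|\partial_bz|\le Ck^2$ and $|Q_b[z]|\le Ck^{14}$ for $b\in\cD$ and $[x]=1$.

\begin{lemma}\label{lem:frame}
Let $[x]=1$ and $a\in L\in\cL$.
\begin{itemize}
\item[(i)] Suppose that $x$ is regular for $a$. Then $|\partial_bz_a|\le C$ and $Q_b[z_a]\le C/g_a$ for all $b\in\cV_a$, and $Q_b[z_a]\le-k/(Cg_a)$ for at least $k/2$ of these vectors. If $x$ is positive for $a$, then also $\frac12\le\partial_bz_a\le3$ for all $b\in\cV_a$.
\item[(ii)] Consider the pair $\cB_{a,L}$ with the frame of $a$ or of $L$, or the pair $\cC_L$ with the frame of $L$. If $x$ is positive for that frame, then
\[
\tfrac12\le\partial_{b^i}z\le3\quad(i=0,1),\qquad\max_iQ_{b^i}[z]\le\frac{\kappa_1}{10g},\qquad\min_iQ_{b^i}[z]\le-\frac{\kappa_1}g .
\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{crude}, deleting from $b$ the term with the factor $\delta^{2/5}$ or $\delta^{4/5}$ changes $\partial_bz$ and $Q_b[z]$ by at most $1/R$. The estimates below leave room for this, so we delete it. Then $b$ vanishes on $S_0$ and takes a constant value $h_i\ge0$ on $S_i$, with $1-1/k\le\bar h\le2$.

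We have $\partial_bY_i=h_i$ and $\mu(b)=0$. Since $\nu$ is a Hilbertian seminorm with $\nu(b)\le k^{-8}$, it follows that $|\partial_b\nu|+|\partial_b^2\nu|\le2k^{-6}$. Thus $|\partial_bg|\le C$ and $|\partial_b^2g|\le C/g$. At a positive point, moreover,
\[
\partial_bg=\bar h+O(k^{-6}),\qquad\partial_b^2g=O(k^{-6}).
\]
At a regular point, with $\vartheta=1-\kappa_0\overline{g/r}\in[1-\kappa_0,1]$,
\begin{equation}\label{zderivatives}
\partial_bz=\vartheta\,\partial_bg-\frac{\kappa_0}m\sum_i\frac{Y_ih_i}{r_i},\qquad
\partial_b^2z=\vartheta\,\partial_b^2g-\frac{\kappa_0}m\sum_i\frac{(gh_i-Y_i\partial_bg)^2}{r_i^3}.
\end{equation}
This gives all the claims on $\partial_bz$, as well as $Q_b[z]\le C/g$.

(i) For $b=b_j$ we have $h_j=k$. At least half of the indices $j$ satisfy $r_j\le2\bar r\le g/\kappa_0$. For these, the $j$-th term of the last sum in \eqref{zderivatives} is at least $k^2/(Cg)$. Since $m=k$, the claim follows.

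(ii) Both vectors have $h_i=1$ for all but at most two indices, and their values of $\bar h$ differ by $k/m\ge\frac12$. Put $A_i=\partial_{b^i}g$. For every $y\in\R$,
\[
(g-yA_0)^2+(g-yA_1)^2\ge g^2\frac{(A_0-A_1)^2}{A_0^2+A_1^2}\ge\frac{g^2}{50}.
\]
Since $\bar r\le2g$, there are at least $m/3$ indices with $r_i\le4g$ at which both vectors have $h_i=1$. Hence
\[
\partial_{b^0}^2z+\partial_{b^1}^2z\le Ck^{-6}-\frac{\kappa_0}{9600\,g},\qquad\partial_{b^i}^2z\le Ck^{-6}.
\]
As $10\theta(\partial_bz)^2/z\le360\theta/g$ and $g\le C$, the claim follows from the choice of $\kappa_1$ and $\theta$.
\end{proof}

\subsection{Barriers attached to lines}
Let $H(s)=(s/(1+s))^\theta$ for $s\ge0$. Then
\[
H'=\frac{\theta H}{s(1+s)},\qquad -H''=\frac{\theta H(1+2s-\theta)}{s^2(1+s)^2},
\]
and consequently
\begin{equation}\label{H}
(H')^2\le2\theta H|H''|,\qquad|H''|\ge\frac\theta{2(1+s)^3},\qquad1-H\ge\frac\theta{1+s},\qquad(1-H)^2\le\frac{H'}\theta .
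\end{equation}
Set $t_0=\delta^{9/10}$, $t_1=\delta^{4/5}$, $t_2=\delta^{2/5}$, and define on $[0,1]$
\begin{align*}
\sigma(t)&=1+H(kt/\delta)+R^2H(t/t_1),&\tau(t)&=R^7H(t/t_2),\\
\alpha(s)&=s\,\sigma(1-s),&\beta(s)&=s\,\tau(1-s)+s(1-s)+R^{-1}H(s/\delta).
\end{align*}
Every summand of $\alpha$ and $\beta$ is nonnegative and concave. By \eqref{parameters},
\begin{equation}\label{small}
R^2H(t/t_1)\le1/R\ \text{ if }t\le t_0,\qquad\tau(t)\le1/R\ \text{ if }t\le\delta^{1/2}.
\end{equation}

For $L\in\cL$, let $\Delta_L$ be the set of probability vectors supported in $L$, and define
\begin{equation}\label{vL}
v_L(x):=\max_{\xi\in\Delta_L}\big\{\xi\cdot x+\delta\Lambda(\xi,x)\big\},\qquad\Lambda(\xi,x):=\sum_{c\in L}\big[\alpha(\xi_c)z_c(x)+\beta(\xi_c)z_L(x)\big].
\end{equation}
For $x\notin\R\one$, the function in braces is strictly concave in $\xi$. Since $H'(0^+)=\infty$, the maximizer has $\xi_c>0$ for all $c\in L$. By the implicit function theorem, $v_L$ is smooth off $\R\one$, and $\nabla v_L=\xi+\delta\nabla_x\Lambda$. In particular $|\nabla v_L|\le\frac32$, and
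\begin{equation}\label{vLbounds}
\max_{c\in L}\,(x_c+\delta z_c)\le v_L(x)\le\max_{c\in L}x_c+C\delta R^7[x].
\end{equation}
We also note that if $\xi\in\Delta_L$, $a\in L$ and $t=1-\xi_a\le t_2$, then
\begin{equation}\label{weights}
|\alpha(\xi_a)-\sigma(t)|+\sum_{c\in L\setminus\{a\}}\alpha(\xi_c)+\Big|\sum_{c\in L}\beta(\xi_c)-\tau(t)\Big|\le\frac{3k}R .
\end{equation}

\begin{lemma}\label{lem:gap}
Let $[x]=1$ and $a\in L\in\cL$. If $x_c\le x_a-\eta/2$ for all $c\in L\setminus\{a\}$, then
\[
v_L(x)\le x_a+2\delta z_a-\delta\eta^2 .
\]
\end{lemma}

\begin{proof}
Let $\xi\in\Delta_L$ and $t=1-\xi_a$, so that $\xi\cdot x\le x_a-t\eta/2$. If $t\ge t_0$, the expression in braces in \eqref{vL} is at most $x_a-\delta$. If $t<t_0$, put $s=kt/\delta$. By \eqref{H}, \eqref{small} and \eqref{weights}, the expression is at most
\[
x_a+\delta\Big(2z_a-\frac{\theta z_a}{1+s}-\frac{s\eta}{2k}+\frac{Ck}R\Big).
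\]
Distinguishing $s\le1$ from $s>1$, we see that one of the two subtracted terms is at least $2\eta^2$.
\end{proof}

The next lemma says that where $v_L$ is almost the lowest barrier and the rounding is under way, Lemma~\ref{lem:frame}(ii) is available.

\begin{lemma}\label{lem:positive}
Let $[x]=1$ and $L\in\cL$, and suppose that
\begin{equation}\label{almostmin}
v_L(x)\le v_{L'}(x)+\delta^2\qquad\text{for all }L'\in\cL .
\end{equation}
If the maximizer in \eqref{vL} satisfies $\max_c\xi_c\le1-t_0$, then $x$ is positive for $L$ and for every $a\in L$.
\end{lemma}

\begin{proof}
Let $M_1\ge M_2$ be the two largest entries of $x$ on $L$. From
\[
M_1\le v_L(x)\le M_1-t_0(M_1-M_2)+C\delta R^7
\]
we get $M_1-M_2\le CR^7\delta^{1/10}\le\eta$. Given $c\in L$, choose $c'\in L\setminus\{c\}$ with $x_{c'}\ge M_2$, and test \eqref{vL} with $(1-\delta^{19/20})e_c+\delta^{19/20}e_{c'}$. This yields
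\begin{equation}\label{lower}
v_L(x)\ge x_c+2\delta z_c-\delta/R\qquad\text{for all }c\in L .
\end{equation}

We claim that $\max_{L'\setminus L}x\ge M_1-\eta$ for every $L'\in\cL\setminus\{L\}$. By \eqref{vLbounds} and \eqref{almostmin}, $\max_{L'}x\ge M_1-\eta/2$. If the claim fails, this maximum is attained at the common point $c$ of $L$ and $L'$, and $x\le x_c-\eta/2$ on $L'\setminus\{c\}$. Lemma~\ref{lem:gap} and \eqref{lower} then give $v_{L'}(x)\le v_L(x)-\delta\eta^2/2$, which contradicts \eqref{almostmin}.

In the frames under consideration, $(x)_{S_0}\le M_1$, and every $S_i$ with $i\ge1$ has the form $L'\setminus L$ or $L\setminus\{a\}$. The claim and the bound $M_2\ge M_1-\eta$ complete the proof.
\end{proof}

\begin{proposition}\label{prop:line}
Let $[x]=1$ and $L\in\cL$. Suppose that \eqref{almostmin} holds and that $x$ is regular for every point of $L$. If the numbers $s_b$ satisfy $|s_b-\delta^{-1}\partial_bv_L(x)|\le1/R$, then
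\[
\sum_{b\in\cD}\chi_b(s_b)\,\partial_b^2v_L(x)\le-\delta R^{-51}.
\]
\end{proposition}

\begin{proof}
Let $\xi$ be the maximizer in \eqref{vL}, and let $\xi_a$ be its largest entry. Write $t=1-\xi_a$, $\sigma=\sigma(t)$ and $\tau=\tau(t)$. As $t$ increases, the negative sign will come first from $\cV_a$, then from $\cB_{a,L}$, and finally from $\cC_L$.

\smallskip
\textbf{Step 1 (second derivatives).}
For $c\in L$ put $D_c=|\alpha''(\xi_c)|z_c+|\beta''(\xi_c)|z_L$. Let $\dot\xi=\partial_b\xi$, so that $\sum_c\dot\xi_c=0$. Differentiating \eqref{vL} twice, we obtain for every $\ell\in\R$
\[
\delta^{-1}\partial_b^2v_L=\partial_b^2\Lambda+\sum_{c\in L}\Big[2\big(b_c/\delta+\alpha'(\xi_c)\partial_bz_c+\beta'(\xi_c)\partial_bz_L-\ell\big)\dot\xi_c-D_c\dot\xi_c^2\Big],
\]
where $\partial_b^2\Lambda$ is taken at fixed $\xi$. Each bracket is at most the square of the inner parenthesis divided by $D_c$. That parenthesis is the sum of four terms containing $H'$ and of $b_c/\delta+X_c-\ell$, where
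\[
X_c=\sigma(1-\xi_c)\,\partial_bz_c+\big(\tau(1-\xi_c)+1-2\xi_c\big)\partial_bz_L,\qquad|X_c|\le Ck^2R^7 .
\]
We bound its square by five times the sum of the five squares. For a term containing $H'$, we keep only the corresponding $H''$ term of $D_c$ and use the first inequality in \eqref{H}. The result is
\begin{equation}\label{hessian}
\delta^{-1}\partial_b^2v_L\le\sum_{c\in L}\big(\alpha(\xi_c)Q_b[z_c]+\beta(\xi_c)Q_b[z_L]\big)+5\sum_{c\in L}\frac{(b_c/\delta+X_c-\ell)^2}{D_c}.
\end{equation}
From \eqref{crude} and \eqref{H} we have, for all $c\in L$,
\begin{equation}\label{Dc}
D_c\ge\frac\eta C\Big(1+\frac{R^7}{t_2}H'\Big(\frac{1-\xi_c}{t_2}\Big)\Big),\qquad D_c\ge\frac{\eta}{CR\,\delta^2(1+\xi_c/\delta)^3}.
\end{equation}
If $t\le t_2$, we also have
\begin{equation}\label{Da}
D_a\ge\frac{g_a\,(k/\delta)^2}{C(1+kt/\delta)^3},\qquad D_a\ge\frac\eta{Ct_i^2}\quad\text{whenever }t\le t_i,\ i\in\{1,2\}.
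\end{equation}

When $t\le t_2$, these bounds give $D_c\ge\eta\delta^{-1/5}/(CR)$ for every $c\in L$, so $\sum_cX_c^2/D_c\le1/R$. Together with \eqref{weights}, this shows that for $t\le t_2$,
\begin{align}
s_b&=b\cdot\xi/\delta+\sigma\,\partial_bz_a+\tau\,\partial_bz_L+O(R^{-1/2}),\label{slope}\\
\delta^{-1}\partial_b^2v_L&\le\sigma Q_b[z_a]+\tau Q_b[z_L]+J_b+R^{-1/2},\qquad J_b:=\frac{10}{\delta^2}\min_{\ell\in\R}\sum_{c\in L}\frac{(b_c-\ell)^2}{D_c}.\label{hessian2}
\end{align}
Let $j_0$ be the index with $L=L_{a,j_0}$. The vectors of $\cV_a$, $\cB_{a,L}$ and $\cC_L$ vanish at $a$ and are constant on $L\setminus\{a\}$. Taking $\ell$ equal to that constant and using \eqref{Da}, we find
\begin{equation}\label{J}
\begin{aligned}
J_b&\le1/R&&\text{if }b\in\cB_{a,L}\cup\cC_L\text{ and }t\le t_2,\\
J_b&\le1/R&&\text{if }b\in\cV_a\setminus\{b_{j_0}\}\text{ and }t\le t_1,\\
J_b&\le C(1+kt/\delta)^3/g_a&&\text{if }b=b_{j_0}\text{ and }t\le t_2 .
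\end{aligned}
\end{equation}

\textbf{Step 2 (active directions).}
By \eqref{hessian} with $\ell=0$ and by \eqref{Dc}, a coordinate vector $b$ has $\partial_b^2v_L\le R/\delta$. So the coordinate vectors add at most $NR\delta^3$ to the sum, and we disregard them from now on. By the \emph{contribution} of a set of vectors we mean the sum of $\delta^{-1}\chi_b(s_b)\partial_b^2v_L$ over that set. It suffices to show that the total contribution is at most $-R^{-50}/C$.

Call $b$ \emph{active} if $\chi_b(s_b)\ne0$. Then $s_b\le2R^8$, and since $|\partial_b\Lambda|\le Ck^2R^7$,
\begin{equation}\label{active}
b\cdot\xi\le3R^8\delta .
\end{equation}
For $c\ne a$ we have $\xi_c\le\frac12$, so every vector of $\cV_c$ or $\cB_{c,L'}$ has $b\cdot\xi\ge\delta^{4/5}/2$ and is inactive. For $L'\ne L$, every vector of $\cB_{a,L'}$ or $\cC_{L'}$ has $b\cdot\xi\ge t$, because $L\cap L'$ contains at most one point. Also $b_{j_0}\cdot\xi\ge kt$. Consequently, if $t\ge t_0$, all active vectors belong to
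\[
(\cV_a\setminus\{b_{j_0}\})\cup\cB_{a,L}\cup\cC_L .
\]
Moreover, if $t\ge t_0$, then $x$ is positive for $a$ and for $L$ by Lemma~\ref{lem:positive}.

\smallskip
\textbf{Step 3 (the case $t<t_0$).}
Here $1\le\sigma\le3$ and $\tau\le1/R$. By \eqref{slope} and Lemma~\ref{lem:frame}(i), for $b_j\in\cV_a$ with $j\ne j_0$ we have $|s_{b_j}|\le C$, so its coefficient lies in $[1/C,1]$. For $j=j_0$ we have $s_{b_j}\ge kt/\delta-C$, so its coefficient is at most $C(1+kt/\delta)^{-3}$. By \eqref{hessian2}, \eqref{J} and Lemma~\ref{lem:frame}(i), the contribution of $\cV_a$ is at most
\[
(Ck-k^2/C)/g_a\le-1 .
\]

Let $b$ be an active vector of $\cB_{a,L'}$ or $\cC_{L'}$ with $L'\ne L$. On $L$ its entries are zero or lie in $[1,2k]$. By \eqref{active}, $\xi_c\le3R^8\delta$ whenever $b_c\ne0$. Taking $\ell=0$ and using the second bound in \eqref{Dc}, we get $J_b\le Ck^{13}R^{25}$. Hence every active vector outside $\cV_a$ satisfies $\delta^{-1}\partial_b^2v_L\le R^{26}$. These vectors contribute at most $k^4R^{-24}$ in total.

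\smallskip
\textbf{Step 4 (the case $t_0\le t\le t_2$ and $\tau\le R^5/4$).}
By \eqref{slope} and Lemma~\ref{lem:frame}(ii), the vectors of $\cB_{a,L}\cup\cC_L$ have $s_b\le3\tau+R^3<R^5$. Thus $\cC_L$ is inactive, and both vectors of $\cB_{a,L}$ have coefficient $R^{-50}$. We use \eqref{hessian2} and \eqref{J}, and apply Lemma~\ref{lem:frame}(ii) to both frames. This shows that $\cB_{a,L}$ contributes at most
\begin{equation}\label{gain}
-\tfrac12\kappa_1R^{-50}\sigma/g_a .
\end{equation}

Suppose that some $b_j\in\cV_a$, $j\ne j_0$, is active. Then \eqref{active} gives $t\le\delta^{1/2}$, so $\tau\le1/R$. By \eqref{slope} and Lemma~\ref{lem:frame}(i),
\[
\bar s/4\le s_{b_j}\le4\bar s\quad\text{for all }j\ne j_0,\qquad\text{where }\bar s=\delta^{-3/5}t+\sigma .
\]
Since one of these vectors is active, $\sigma\le\bar s\le8R$. This forces $t\le t_1$, so \eqref{J} applies. If $\bar s\le R/4$, the coefficients of these vectors are comparable up to an absolute factor, and their contribution is negative by Lemma~\ref{lem:frame}(i). If $\bar s>R/4$, the coefficients are at most $CR^{-100}$. The contribution is then at most $CkR^{-100}\sigma/g_a$, which is absorbed by \eqref{gain}.

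\smallskip
\textbf{Step 5 (the case $t\le t_2$ and $\tau>R^5/4$).}
Now $t>\delta^{1/2}$ by \eqref{small}, so $\cV_a$ is inactive. For the four vectors of $\cB_{a,L}\cup\cC_L$, formulas \eqref{slope}--\eqref{J} give
\[
s_b=\tau\,\partial_bz_L+O(R^3),\qquad\delta^{-1}\partial_b^2v_L\le\tau Q_b[z_L]+R^3 .
\]
If $\tau\le R^6/4$, both vectors of $\cB_{a,L}$ have coefficient $R^{-50}$. If $\tau>R^6/4$, both vectors of $\cC_L$ do. The remaining two coefficients lie in $[0,R^{-50}]$. By Lemma~\ref{lem:frame}(ii), the total contribution is at most
\[
R^{-50}\big(-\tfrac7{10}\kappa_1\tau/g_L+4R^3\big)\le-R^{-50}.
\]

\textbf{Step 6 (the case $t>t_2$).}
Again $\cV_a$ is inactive. Since $1-\xi_c>t_2$ for all $c$, the number $\bar\beta=\sum_{c\in L}\beta(\xi_c)$ lies in $[R^7/2,2R^7]$. For $b\in\cB_{a,L}\cup\cC_L$ we have
\[
s_b=b\cdot\xi/\delta+\bar\beta\,\partial_bz_L+O(R^3).
\]
Thus $\cB_{a,L}$ is inactive, while both vectors of $\cC_L$, which vanish on $L$, have coefficient $R^{-50}$. For the latter we use \eqref{hessian} with $\ell=R^7\partial_bz_L$. Then
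\[
|X_c-\ell|\le Ck^2\Big(R^2+R^7\Big(1-H\Big(\frac{1-\xi_c}{t_2}\Big)\Big)\Big).
\]
By the last inequality in \eqref{H} and the first in \eqref{Dc}, the last sum in \eqref{hessian} is at most $Ck^{15}(R^4+R^7t_2)$. Therefore $\delta^{-1}\partial_b^2v_L\le\bar\beta Q_b[z_L]+R^5$. By Lemma~\ref{lem:frame}(ii), the contribution is at most $-R^{-50}$.
\end{proof}

\subsection{Barriers attached to points}
Fix $a\in P$, and let $Y_j$ and $\mu$ refer to the frame of $a$. Put
\[
x'=x-x_a\one-\sum_{j=1}^kY_j\one_{E_{a,j}},\qquad d=\big(\bar Y^2+\mu^2+\eta^2|x'|^2\big)^{1/2}.
\]
Then $d$ is a Hilbertian seminorm, with kernel
\[
Z_a:=\operatorname{span}\{\one,w_{a,1},\dots,w_{a,k}\}.
\]
For $Y\neq0$ define $\rho>0$ by
\[
\frac1k\sum_{j=1}^k\sqrt{1+y_j^2}=2,\qquad y_j:=Y_j/\rho,
\]
and put $\rho=0$ if $Y=0$. Then $\rho\le\overline{|Y|}\le2\rho$. Since $x'_a=0$ and $x'=x-(x)_{S_j}$ on $E_{a,j}$, we have
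\begin{equation}\label{xprime}
|x'|\le3[x],\qquad[x]\le|x'|+4k^2\rho .
\end{equation}
On $\{\rho>0\}$ let $\zeta=d/\rho$, and define
\[
K_a:=\{\rho>0,\ \zeta\le1/6\},\qquad\psi_a:=3C_0\,\rho\,(7\zeta)^\gamma,\qquad v_a:=x_a+\delta\psi_a .
\]
As $\gamma$ is even, $v_a$ is smooth on $\{\rho>0\}$. By \eqref{xprime},
\begin{equation}\label{rholower}
\eta[x]\le\rho/5\qquad\text{in }K_a .
\end{equation}

Let $F$ be admissible near $\nabla v(x)$. We say that a smooth function $v$ is a \emph{strict $F$-supersolution at $x$} if the following two conditions hold:
\begin{itemize}
\item $\partial_w^2v(x)<0$ for each $w=w_{c,j}$ with $\partial_wv(x)=0$;
\item $\tr\big(D^2F(\nabla v)D^2v\big)(x)<0$, where a term of $W$ with $\partial_wv(x)=0$ counts as $-\infty$.
\end{itemize}
This is an open condition on $(\nabla v(x),D^2v(x))$. If it holds throughout an open set, then $0$ is a regular value of each $\partial_wv$ there. Hence $|\partial_wv|^{p-2}\partial_wv\in W^{1,1}_{\loc}$, and $v$ is an $F$-supersolution in the weak sense.

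\begin{proposition}\label{prop:point}
In $K_a$ we have $|\nabla v_a-e_a|\le C_\gamma\delta\zeta^{\gamma-1}$. If $x\in K_a\setminus Z_a$ and $F$ is admissible near $\nabla v_a(x)$, then $v_a$ is a strict $F$-supersolution at $x$.
\end{proposition}

\begin{proof}
For a vector $b$ let $h_i=\partial_bY_i$. Implicit differentiation gives
\begin{equation}\label{rho}
\partial_b\rho=\frac1{k\Sigma}\sum_i\frac{y_ih_i}{\sqrt{1+y_i^2}},\qquad\partial_b^2\rho=\frac1{k\Sigma\rho}\sum_i\frac{(h_i-y_i\partial_b\rho)^2}{(1+y_i^2)^{3/2}},
\end{equation}
where $\Sigma=\frac1k\sum_iy_i^2(1+y_i^2)^{-1/2}\in[1,2]$. Hence $|\nabla\rho|\le C$ and $|D^2\rho|\le C/\rho$. Likewise $|\nabla d|\le C$ and $|D^2d|\le C/d$. So in $K_a$,
\begin{equation}\label{psi}
|\nabla\psi_a|\le C_\gamma\zeta^{\gamma-1},\qquad|D^2\psi_a|\le C_\gamma\zeta^{\gamma-2}/\rho .
\end{equation}

Consider $b=k\one_{E_{a,j}}+s\one_{P\setminus\{a\}}$ with $|s|\le1$. This covers both $b_j\in\cV_a$ and $w_{a,j}$. We have $d(b)=|1+s|$, $h_j\ge k-1$ and $\overline{|h|}\le2$. At least half of the indices satisfy $|y_j|\le4$. By \eqref{rho},
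\begin{equation}\label{rho2}
|\partial_b\rho|\le2\ \text{ and }\ \partial_b^2\rho\ge0\ \text{ for all }j,\qquad\partial_b^2\rho\ge\frac k{C\rho}\ \text{ for at least }k/2\text{ indices }j .
\end{equation}
Put $A=3C_07^\gamma(\gamma-1)\ge1$. For $b\in\cV_a$ it follows that
\[
|\delta^{-1}\partial_bv_a|\le C_\gamma,\qquad\partial_b^2\psi_a\le C_\gamma\zeta^{\gamma-2}/\rho-A\zeta^\gamma\partial_b^2\rho .
\]
In particular, the coefficients of these vectors lie in $[1/C_\gamma,1]$. For $b\in\cV_c$ with $c\ne a$ we have $\partial_bv_a\ge\delta^{2/5}/2$, so the coefficient vanishes. Also $|\partial_wv_a|\ge\frac12$ for $w=w_{c,j}$ with $c\ne a$. Therefore the terms of $D^2(F-W_a)(\nabla v_a)$ which do not come from $\cV_a$ have total norm at most $k^8(R^{-50}+2\lambda)+\lambda\le1$. With \eqref{psi} and \eqref{rho2}, we conclude that
\begin{equation}\label{smoothpart}
\tr\big(D^2(F-W_a)(\nabla v_a)D^2v_a\big)\le\frac{\delta\zeta^{\gamma-2}}\rho\Big(C_\gamma k-\frac{k^2\zeta^2}{C_\gamma}\Big).
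\end{equation}

Along $w=w_{a,j}$, both $x_a$ and $d$ are constant. Hence
\[
\partial_wv_a=-\delta A\zeta^\gamma\partial_w\rho,\qquad\partial_w^2v_a=\delta A\zeta^\gamma\big(\gamma(\partial_w\rho)^2/\rho-\partial_w^2\rho\big).
\]
If $\partial_w\rho=0$, then $\partial_w^2\rho>0$ by \eqref{rho}, so $\partial_w^2v_a<0$ as required. Since $p<2$, \eqref{rho2} gives $|\partial_w\rho|^{p-2}\ge\frac12$, and
\begin{equation}\label{singularpart}
\begin{aligned}
\tr\big(D^2W_a(\nabla v_a)D^2v_a\big)&=\lambda(p-1)(\delta A\zeta^\gamma)^{p-1}\sum_w\Big(\frac{\gamma|\partial_w\rho|^p}\rho-|\partial_w\rho|^{p-2}\partial_w^2\rho\Big)\\
&\le\lambda(p-1)(\delta A\zeta^\gamma)^{p-1}\,\frac{4\gamma k-k^2/C}\rho\le-\frac{\delta\,k^{-M_0}\zeta^{\gamma(p-1)}}\rho .
\end{aligned}
\end{equation}
In the last step we used $\lambda(p-1)\ge\delta^{31}=k^{-M_0}$.

If $\zeta\ge k^{-1/4}$, both \eqref{smoothpart} and \eqref{singularpart} are negative. If $0<\zeta<k^{-1/4}$, then by \eqref{gamma}
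\[
C_\gamma k\,\zeta^{\gamma(2-p)-2}\le C_\gamma k^{-M_0-1}<k^{-M_0},
\]
so their sum is negative.
\end{proof}

\subsection{Gluing}

\begin{lemma}\label{lem:glue}
Let $a\in P$ and $x\notin\R\one$.
\begin{itemize}
\item[(i)] If $x\in K_a$, there is a line $L\in\cL$ through $a$ with $\max_Lx=x_a$. If also $\zeta(x)\ge1/7$, this line satisfies $v_L(x)<v_a(x)$.
\item[(ii)] If $\kappa_0\bar r\ge g/4$ at $x$ for the frame of $a$, then $x\in K_a$, and $v_a(x)<v_L(x)$ for every $L\in\cL$ through $a$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $[x]=1$.

(i) Since $\overline{|Y|}\ge\rho$ and $\bar Y\le\rho/6$, some $j$ has $Y_j\le-5\rho/12$. Let $L=L_{a,j}$. For $c\in L\setminus\{a\}$ we have, by \eqref{rholower},
\[
x_c-x_a\le Y_j+\mu\le-\rho/4\le-\eta .
\]
Also $|\bar Y|+\nu\le\rho$, so $z_a\le C_0\rho$. Lemma~\ref{lem:gap} gives $v_L\le x_a+2C_0\delta\rho$, which is less than $v_a$ when $\zeta\ge1/7$.

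(ii) From $\bar r\le g+2\rho$ we get $g\le10\kappa_0\rho$. By \eqref{xprime}, $d\le4(|\bar Y|+\nu)\le4C_0g$. Thus $\rho>0$ and $\zeta\le40C_0\kappa_0<1/7$. It follows that
\[
\psi_a\le147C_0\,\zeta d\le23520\,C_0^3\kappa_0\,g<g/4\le z_a .
\]
Now use \eqref{vLbounds}.
\end{proof}

We define the upper barrier by
\[
\overline u(x):=\min\Big(\{v_L(x):L\in\cL\}\cup\{v_a(x):a\in P,\ x\in K_a\}\Big).
\]
Let $\overline u^*$ be the function obtained in the same way with $\cL^*$ in place of $\cL$, and put
\[
\underline u(x):=-\overline u^*(-x).
\]
Both barriers satisfy \eqref{invariance}. By \eqref{rholower} and Lemma~\ref{lem:glue}(i), near any point off $\R\one$ the function $\overline u$ is the minimum of finitely many smooth functions with gradients bounded by $\frac32$. It is also continuous on $\R\one$. Hence $\overline u$ and $\underline u$ are Lipschitz.

\begin{lemma}\label{lem:order}
We have $v_L\ge\underline u+\delta\eta[x]/C$ in $\R^N$ and $v_a\ge\underline u+\delta\psi_a$ in $K_a$. In particular $\underline u\le\overline u$. No function $u$ with $\underline u\le u\le\overline u$ near the origin is differentiable at the origin.
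\end{lemma}

\begin{proof}
Let $\mathsf m(x)=\min_{L\in\cL}\max_Lx$. By \eqref{crude} and \eqref{vLbounds}, $v_L\ge\mathsf m+\delta\eta[x]/C$. By Lemma~\ref{lem:glue}(i), $v_a\ge\mathsf m+\delta\psi_a$ in $K_a$. The same bounds for $\cL^*$ give
\[
\underline u(x)\le\max_{L^*\in\cL^*}\min_{L^*}x\le\mathsf m(x),
\]
where the last inequality holds because every $L^*$ meets every $L$. This proves the first assertion.

Suppose that $u$ is differentiable at $0$, with gradient $\xi$. By homogeneity, $\underline u(x)\le\xi\cdot x\le\overline u(x)$ for all $x$. Fix $a\in P$ and $x_0\in Z_a\setminus\R\one$. The space $Z_a$ is the same for $\cL$ and $\cL^*$, so the two barriers show that $\xi\cdot x-x_a$ vanishes to order $\gamma$ at $x_0$. Hence $\xi=e_a$. This cannot hold for every $a$.
\end{proof}

\section{Proof of the main theorems}\label{sect:proof}

We first show that the barriers trap a solution for every integrand close enough to the model.

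\begin{proposition}\label{prop:trap}
Assume \eqref{range}. Let $G$ be admissible on $B_4$, and let $r>0$. There is $\epsilon>0$ with the following property. If $F$ is a standard integrand which is admissible on $B_r(e_a)$ for every $a\in P$, and if $|\nabla F-\nabla G|\le\epsilon$ in $B_4$, then there is a continuous $F$-solution $u\in W^{1,p}(B_1)$ with
\[
\underline u\le u\le\overline u\qquad\text{in }B_1 .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1 (choice of $\epsilon$).}
By Proposition~\ref{prop:point}, there is $\zeta_0\in(0,1/7)$ such that $|\nabla v_a-e_a|<r$ on $K_a\cap\{\zeta\le\zeta_0\}$ for all $a$. The sets
\[
\Gamma_a=\{x\in K_a:\ x\cdot\one=0,\ |x|=1,\ \zeta_0\le\zeta\le1/7\}
\]
are compact by \eqref{rholower}, and $v_a$ is a strict $G$-supersolution at each point of $\Gamma_a$. Hence there is $\varrho_0\in(0,\frac14)$ such that the following holds for all $a$ and all $x_0\in\Gamma_a$. The closed ball $\overline{B_{\varrho_0}(x_0)}$ lies in $K_a$, we have $\delta\psi_a\ge2\varrho_0^3$ on it, and $v_a+\varrho_0|x-x_0|^2$ is a $G$-supersolution in its interior. We choose $\epsilon\in(0,\lambda]$ with
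\begin{equation}\label{epsilon}
32N\epsilon\delta^{-4}<\varrho_0^2 .
\end{equation}

\textbf{Step 2 (removing the axis).}
Put $u_0=(\overline u+\underline u)/2$. For $0<h<\frac12$, let $\Omega_h=\{x\in B_1:[x]>h\}$, and let $u_h$ minimize $\int_{\Omega_h}F(\nabla u)\,dx$ with boundary values $u_0$. By fact (a), $u_h$ is continuous on $\overline{\Omega_h}$. We claim that $u_h\le\overline u$.

Suppose instead that $M=\max(u_h-\overline u)>0$. Let $x_0\in\Omega_h$ be any maximum point, and let $v$ be any of the functions $v_L$, $v_a$ which realizes the minimum defining $\overline u(x_0)$. We first show that
\begin{equation}\label{inner}
v=v_a\ \text{ for some }a,\quad\text{and}\quad\zeta(x_0)<\zeta_0 .
\end{equation}

For this purpose we rescale as in \eqref{invariance}, so that $x_0\cdot\one=0$ and $|x_0|=1$. This preserves the equation, the barriers and $u_0$. We keep the notation $u_h$, $\Omega_h$, $M$ for the rescaled objects. Suppose that $A,\varrho>0$ are such that $v\ge\overline u$ and $v-\underline u\ge2A\varrho^2$ on $\overline{B_\varrho(x_0)}$. Put $D=B_\varrho(x_0)\cap\Omega_h$ and
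\[
\tilde v=v+A|x-x_0|^2+M-A\varrho^2 .
\]
On $\partial D\cap\partial B_\varrho(x_0)$ we have $u_h\le\overline u+M\le\tilde v$. On $\partial D\cap\partial\Omega_h$ we have $u_h=u_0\le v-A\varrho^2\le\tilde v$. Thus
\begin{equation}\label{touch}
u_h\le\tilde v\ \text{ on }\partial D,\qquad u_h(x_0)=\tilde v(x_0)+A\varrho^2 .
\end{equation}

Suppose that $v=v_L$. Take $A=\delta^2$ and $\varrho=\delta^3$, which is allowed by Lemma~\ref{lem:order}. By Lemma~\ref{lem:glue}(ii), we have $\kappa_0\bar r<g/4$ at $x_0$ for the frame of every point of $L$. By \eqref{crude}, each $x\in B_\varrho(x_0)$ is regular for all these frames. It also satisfies $v_L(x)\le v_{L'}(x)+\delta^2[x]$ for all $L'\in\cL$. Proposition~\ref{prop:line}, applied at $x/[x]$ with $s_b=\delta^{-1}\partial_b\tilde v(x)$, gives
\[
\operatorname{div}\nabla F_0(\nabla\tilde v)\le-\tfrac12\delta R^{-51}+2k^8\delta^2<0\qquad\text{in }B_\varrho(x_0).
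\]
Since $G$ is admissible and $|\nabla W|\le4k^8\lambda$ in $B_4$, we can add a linear function to $F_0$ so that $|\nabla F-\nabla F_0|\le k^9\lambda$ in $B_4$. Lemma~\ref{lem:comp}, with $\kappa=\delta^4$, and \eqref{touch} yield
\[
\delta^8\le16Nk^9\lambda\,\delta^3\delta^{-4}=16Nk^9\delta^9,
\]
which is false.

Hence $v=v_a$ for some $a$, and $\zeta(x_0)<1/7$ by Lemma~\ref{lem:glue}(i). If $\zeta(x_0)\ge\zeta_0$, then $x_0\in\Gamma_a$, and we take $A=\varrho=\varrho_0$. Lemma~\ref{lem:comp}, applied to $G$ with $\kappa=\delta^4/2$, and \eqref{touch} then contradict \eqref{epsilon}. This proves \eqref{inner}.

\smallskip
\textbf{Step 3 (comparison near $Z_a$).}
We return to the original variables. Take $a$ as in \eqref{inner} for one maximum point, and let $D=\Omega_h\cap K_a\cap\{\zeta<\zeta_0\}$. By Proposition~\ref{prop:point}, $v_a$ is an $F$-supersolution in $D\setminus Z_a$. Since $\nabla F(\nabla v_a)$ is bounded and $Z_a$ has codimension at least two, a cut-off argument shows that $v_a$ is an $F$-supersolution in $D$.

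The function $u_h-v_a$ attains the value $M$ in $D$. On $\partial D$ it is strictly less than $M$. Indeed, it is nonpositive on $\partial\Omega_h$, and equality at a point of $\Omega_h$ with $\zeta=\zeta_0$ is excluded by \eqref{inner}. This contradicts the comparison principle. Therefore $u_h\le\overline u$.

The function $-u_h(-x)$ is also an $F$-solution in $\Omega_h$. The same argument, with $\cL$ and $\cL^*$ interchanged, gives $-u_h(-x)\le\overline u^*(x)$. That is, $u_h\ge\underline u$.

\smallskip
\textbf{Step 4 (passage to the limit).}
Extend $u_h$ by $u_0$ to $B_1$. Since $p<N-1$, functions vanishing near the line $\R\one$ are dense in $W^{1,p}_0(B_1)$. So, as $h\to0$, the functions $u_h$ form a minimizing family in $u_0+W^{1,p}_0(B_1)$. They converge weakly to the minimizer $u$, which is continuous and satisfies $\underline u\le u\le\overline u$.
\end{proof}

It remains to find integrands of the form \eqref{ridge} to which Proposition~\ref{prop:trap} applies. Let $I=[-5k^2,5k^2]$. Note that $|b\cdot\xi|\le4k^2$ for $b\in\cD$ and $\xi\in B_4$. Recall also that $0\le f_b''\le1$, and that $f_b''$ has Lipschitz constant at most $C/\delta$.

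\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $p_1=3/2$. Since $\delta$ is a fixed negative power of $k$, Bertrand's postulate shows that for every $p>1$ close enough to $1$ there is a sufficiently large $k$, with $2k-1$ prime, such that
\[
\delta^{21}\le p-1\le\delta^{20}.
\]
Choose $r'>0$ with $N(r')^{p-1}\le\delta^{19}$. For $b\in\cD$, let $I_b$ be obtained from $I$ by removing the open intervals of radius $r'$ centered at the numbers $b\cdot e_a$, $a\in P$. Put
\[
\tilde f_b(s)=\frac1{2p}\int_{I_b}|s-y|^pf_b''(y)\,dy,\qquad\text{so that}\qquad\tilde f_b''(s)=\frac{p-1}2\int_{I_b}|s-y|^{p-2}f_b''(y)\,dy .
\]
The kernel $\frac{p-1}2|y|^{p-2}$ has mass $1$ on $[-1,1]$, and mass at most $(r')^{p-1}$ on any interval of radius $r'$. Hence $\tilde f_b\in C^2(\R)$, and for $|s|\le4k^2$,
\[
|\tilde f_b''(s)-f_b''(s)|\le C(p-1)(\delta^{-1}+k^2)+N(r')^{p-1}\le\delta^{18}.
\]
Thus $G(\xi)=W(\xi)+\sum_{b\in\cD}\tilde f_b(b\cdot\xi)$ satisfies $|D^2(G-W-F_0)|\le\lambda/2$ in $B_4$. Let $r=\min\{1,r'/(2k^2)\}$, and let $\epsilon$ be given by Proposition~\ref{prop:trap}.

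Now replace the integrals defining the functions $\tilde f_b$ by Riemann sums, and call the resulting integrand $F$. As the mesh tends to zero, $\nabla F\to\nabla G$ uniformly in $B_4$. Moreover $D^2(F-G)\to0$ uniformly in each $B_r(e_a)$, because there $b\cdot\xi$ stays at distance at least $r'/2$ from $I_b$. Absorbing the weights into the $p$-th powers, we see that $F$ has the form \eqref{ridge} with $\phi(t)=t^p/p$. Its directions span $\R^N$, so $F$ is standard.

For a fine enough mesh, Proposition~\ref{prop:trap} and Lemma~\ref{lem:lift} therefore give a weak solution $U$ of \eqref{mainPDE} near $0\in\R^n$ such that
\begin{equation}\label{sandwich}
\underline u(\pi y)\le U(y)-s\cdot y\le\overline u(\pi y).
\end{equation}
The functions $U(hy)/h$ also solve \eqref{mainPDE} and satisfy \eqref{sandwich}, on domains which exhaust $\R^n$ as $h\to0$. In particular, they are bounded by a fixed multiple of $|y|$. By the Caccioppoli inequality and fact (b), on every ball their gradients are eventually bounded by a constant independent of the ball and of $h$.

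A subsequence converges locally uniformly. By the usual monotonicity argument, it also converges in $W^{1,p}_{\loc}$. The limit is an entire Lipschitz solution which satisfies \eqref{sandwich}. Composing with a linear right inverse of $\pi$ and using Lemma~\ref{lem:order}, we see that it is not differentiable at the origin.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orlicz}]
Take $p_1=p$, and fix $k$ so large that all the preceding results and \eqref{range} hold. Let $\Theta$ be smooth and nondecreasing, with $\Theta=0$ on $(-\infty,0]$ and $\Theta=1$ on $[1,\infty)$. For small $h>0$, define $\phi$ by
\[
\phi(0)=0,\qquad\phi'(t)=t^{p-1}\Big(1+\Theta\Big(\frac{t-1}{h^2}\Big)\Big).
\]
This N-function has the properties listed in the theorem, with $q$ depending on $h$. Put
\[
\tilde f_b(s)=\frac1h\int_I\phi\big(|1+h(s-y)|\big)f_b''(y)\,dy .
\]
For $|y|\le10k^2$ we have $h\phi''(1+hy)=h^{-1}\Theta'(y/h)+O(h)$ as $h\to0$. Hence $\tilde f_b''\to f_b''$ uniformly on $[-4k^2,4k^2]$. Fix $h$ so that the difference is less than $\delta^{18}$ for all $b\in\cD$. Then replace the integrals by Riemann sums with nonnegative rational weights, keeping this bound.

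For a large integer $m$ we also have
\[
\frac\lambda p|w_{a,j}\cdot\xi|^p=m\,\phi\big((\lambda/m)^{1/p}|w_{a,j}\cdot\xi|\big)\qquad\text{for }\xi\in B_4 .
\]
Let $F$ be the sum of these right-hand sides and of the Riemann sums evaluated at $s=b\cdot\xi$. Then $F$ is standard and admissible on $B_4$. Proposition~\ref{prop:trap}, with $G=F$ and $r=1$, gives an $F$-solution between $\underline u$ and $\overline u$.

After multiplying $F$ by a common denominator and repeating terms, we may write it in the form \eqref{ridge}. Lemma~\ref{lem:lift} gives a continuous local minimizer of $\mathfrak F_\phi$ in a ball centered at the origin, and this minimizer satisfies \eqref{sandwich}. By Lemma~\ref{lem:order}, it is not differentiable at the origin.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB18} P. Bousquet and L. Brasco, \emph{$C^1$ regularity of orthotropic $p$-harmonic functions in the plane}, Anal. PDE \textbf{11} (2018), 813--854.

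\bibitem{BB20} P. Bousquet and L. Brasco, \emph{Lipschitz regularity for orthotropic functionals with nonstandard growth conditions}, Rev. Mat. Iberoam. \textbf{36} (2020), 1989--2032.

\bibitem{BBJ16} P. Bousquet, L. Brasco and V. Julin, \emph{Lipschitz regularity for local minimizers of some widely degenerate problems}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{16} (2016), 1235--1274.

\bibitem{BBL24} P. Bousquet, L. Brasco and C. Leone, \emph{Singular orthotropic functionals with nonstandard growth conditions}, Rev. Mat. Iberoam. \textbf{40} (2024); arXiv:2211.07308.

\bibitem{BBLV18} P. Bousquet, L. Brasco, C. Leone and A. Verde, \emph{On the Lipschitz character of orthotropic $p$-harmonic functions}, Calc. Var. Partial Differential Equations \textbf{57} (2018), Art. 88.

\bibitem{DS10} D. De Silva and O. Savin, \emph{Minimizers of convex functionals arising in random surfaces}, Duke Math. J. \textbf{151} (2010), 487--532.

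\bibitem{DSV09} L. Diening, B. Stroffolini and A. Verde, \emph{Everywhere regularity of functionals with $\varphi$-growth}, Manuscripta Math. \textbf{129} (2009), 449--481.

\bibitem{EF70} J. Edmonds and D. R. Fulkerson, \emph{Bottleneck extrema}, J. Combinatorial Theory \textbf{8} (1970), 299--306.

\bibitem{FF97} I. Fonseca and N. Fusco, \emph{Regularity results for anisotropic image segmentation models}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{24} (1997), 463--499.

\bibitem{Gia87} M. Giaquinta, \emph{Growth conditions and regularity, a counterexample}, Manuscripta Math. \textbf{59} (1987), 245--248.

\bibitem{Giu03} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem{Kat26} Y. Katgi, \emph{Sharp gradient regularity for planar orthotropic $p$-harmonic functions}, arXiv:2612.15237 (2026).

\bibitem{LOS26} M. Lee, J. Ok and B. Stroffolini, \emph{Lipschitz regularity for orthotropic functionals with general growth}, arXiv:2607.04773 (2026).

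\bibitem{Lie91} G. M. Lieberman, \emph{The natural generalization of the natural conditions of Ladyzhenskaya and Ural'tseva for elliptic equations}, Comm. Partial Differential Equations \textbf{16} (1991), 311--361.

\bibitem{LR18} P. Lindqvist and D. Ricciotti, \emph{Regularity for an anisotropic equation in the plane}, Nonlinear Anal. \textbf{177} (2018), 628--636.

\bibitem{Mar87} P. Marcellini, \emph{Un exemple de solution discontinue d'un probl\`eme variationnel dans le cas scalaire}, preprint, Istituto Matematico ``U. Dini'', Universit\`a di Firenze, 1987.

\bibitem{MX26} Q. Miao and X. Xiao, \emph{$C^{1,\alpha}$-regularity of the planar orthotropic $p$-Laplacian equation}, arXiv:2612.16748 (2026).

\bibitem{Moo20} C. Mooney, \emph{Minimizers of convex functionals with small degeneracy set}, Calc. Var. Partial Differential Equations \textbf{59} (2020); arXiv:1903.03103.

\bibitem{Ric19} D. Ricciotti, \emph{Regularity of the derivatives of $p$-orthotropic functions in the plane for $1<p<2$}, Ann. Acad. Sci. Fenn. Math. \textbf{44} (2019), 1093--1099.

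\bibitem{UU} N. N. Ural'tseva and A. B. Urdaletova, \emph{The boundedness of the gradients of generalized solutions of degenerate quasilinear nonuniformly elliptic equations}, Vestnik Leningrad Univ. Math. \textbf{16} (1984), 263--270.

\end{thebibliography}

\end{document}
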